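# Off-diagonal hypergraph Ramsey numbers: large girth and intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results on the growth of the Ramsey number $r(F,K_n^{(k)})$ of a fixed $k$-graph $F$. First, for every $\varepsilon>0$ there are linear $3$-graphs, of arbitrarily large girth, with $r(F,K_n^{(3)})\ge 2^{n^{1-\varepsilon}}$. The best previous bounds for linear $3$-graphs were quasipolynomial. More generally, in every uniformity, hypergraphs of large girth attain the largest possible tower height. Second, we give an explicit $3$-graph whose Ramsey number grows faster than every quasipolynomial and slower than $2^{n^{\varepsilon}}$ for every $\varepsilon>0$. So there is no polynomial–quasipolynomial–exponential trichotomy.

## 1. Introduction

For a $k$-graph $F$, let $r(F,n)=r(F,K_n^{(k)})$ be the least $N$ such that every $N$-vertex $k$-graph contains a copy of $F$ or an independent set of size $n$. Logarithms are in base $2$. Put $\mathrm{twr}_1(x)=x$ and $\mathrm{twr}_{i+1}(x)=2^{\mathrm{twr}_i(x)}$.

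Erdős and Rado [7] showed that every fixed $k$-graph satisfies
$$r(F,n)\le \mathrm{twr}_{k-1}(n^{O(1)}).\tag{1}$$
For $k=3$, the largest lower bounds known for any fixed $F$ have the form $2^{\Omega(n\log n)}$ [3, 8].

Erdős and Hajnal [6] proved that $r(F,n)$ is polynomial when the $3$-graph $F$ lies in an iterated blowup of an edge. Conlon, Fox, Gunby, He, Mubayi, Suk, Verstraëte and Yu [2] conjectured the converse and proved it when $F$ has at most two tight components. Conlon, He, Nie and Post [4] extended this to five components. Gishboliner, Hajebi and Li [9] then proved the conjecture, with a lower bound $2^{(\log n)^{1+c_F}}$ in all non-polynomial cases. We settle two basic questions about the non-polynomial range.

### Does sparseness limit the growth rate?

A hypergraph has *girth greater than $g$* if it has no Berge cycle of length $2,\dots,g$. Girth greater than $2$ means that it is *linear*: any two edges share at most one vertex.

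Linear $3$-graphs were long believed to have polynomial Ramsey numbers. Conlon, Fox, Gunby, He, Mubayi, Suk and Verstraëte [1] refuted this by finding, for each $C$, a linear $3$-graph with $r(F,n)\ge 2^{(\log n)^C}$. He, Nie, Wigderson and Yu [10] found linear $k$-graphs with $r(F,n)\ge\mathrm{twr}_{k-2}(2^{(\log n)^C})$. To our knowledge these are the best previous bounds. They fall almost a full exponential short of (1).

**Theorem 1.** *For all $k\ge3$, $g\ge2$ and $\varepsilon>0$, there is a $k$-graph $F$ of girth greater than $g$ such that, for all large $n$,*
$$r(F,n)\ge \mathrm{twr}_{k-1}(n^{1-\varepsilon}).$$

By (1), the tower height is best possible.

### Are there only three growth rates?

The growth rates established so far for $3$-graphs are polynomial, quasipolynomial ($n^{(\log n)^{\Theta(1)}}$) and exponential ($2^{n^{\Theta(1)}}$). Whether any $3$-graph lies between these classes is an open problem; see the introduction of [4]. By [9], none lies between the first two. We show that one lies between the last two.

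**Theorem 2.** *There are an explicit $3$-graph $H$, with $17$ vertices and $25$ edges, and constants $c,C>0$ such that, for all large $n$,*
$$2^{2^{c(\log n)^{1/4}}}\le r(H,n)\le 2^{2^{C(\log n)^{2/3}\log\log n}}.$$

Section 2 proves Theorem 1. Sections 3–5 prove Theorem 2 and do not depend on Section 2.

### Notation

We write $\alpha(G)$ for the independence number of $G$.

For a finite alphabet $Q$, we view $Q^T$ as the set of *leaves* of a tree whose *nodes* are the words of length at most $T$. The *level* $|v|$ of a node is its length. The *subtree* $[v]$ is the set of leaves with prefix $v$, and we say that these leaves lie *in* $v$. A node $v$ is *below* $u$ if $u$ is a proper prefix of $v$.

We write $u\wedge v$ for the longest common prefix of $u$ and $v$. The *branching nodes* of a set $A$ of leaves are the nodes $y\wedge z$ with $y,z\in A$ distinct. We write a triple of leaves as $x|yz$ if $x\notin[y\wedge z]$. In a binary tree, every triple has this form for exactly one choice of $x$.

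## 2. Hypergraphs of large girth

A *hole* in a $k$-graph $G$ is a tuple $(A_1,\dots,A_k)$ of vertex sets, not necessarily disjoint, such that no edge has the form $\{a_1,\dots,a_k\}$ with $a_i\in A_i$. In particular, $(\{v\},\dots,\{v\})$ is always a hole.

Call $G$ *$\beta$-porous* if, for every probability measure $\mu$ on $V(G)$, there is a hole whose parts all have measure at least $\beta$.

**Theorem 3.** *For all $k\ge3$ and $j\ge1$ there is $\beta>0$ with the following property. For every $T\ge2$ there is a $\beta$-porous $k$-graph with $\mathrm{twr}_{k-1}(T^j)$ vertices and independence number at most $2^{j+5}T^{j+2}+k-3$.*

The essential point is that $\beta$ does not depend on $T$.

*Proof of Theorem 1 from Theorem 3.* Choose $j$ with $j/(j+2)>1-\varepsilon$, and take $\beta$ from Theorem 3. We obtain $F$ by the standard deletion method, as in [5].

Take a random $k$-graph on $h$ vertices with edge probability $h^{1-k+1/(2g)}$. The expected number of Berge cycles of length at most $g$ is $O(\sqrt h)$. Any $k$ disjoint sets of size $\lfloor\beta h/k\rfloor$ span $\Theta(h^{1+1/(2g)})$ transversal edges in expectation. There are at most $(k+1)^h$ such tuples of sets, so by Chernoff's inequality, with high probability every one of them spans more than $h$ transversal edges.

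Fix a large $h$ and an outcome with this property and at most $h$ short cycles. Delete one edge from each short cycle. The resulting $k$-graph $F$ has girth greater than $g$. It has no hole with all parts of size at least $\beta h$, since such parts would contain disjoint subsets of size $\lfloor\beta h/k\rfloor$.

No $\beta$-porous $k$-graph contains $F$, as we see by taking $\mu$ uniform on the vertices of a copy. Now apply Theorem 3 with $T=\lfloor c\,n^{1/(j+2)}\rfloor$, for a small constant $c>0$. ∎

To prove Theorem 3 we will need holes with disjoint parts.

**Lemma 4.** *Let $G$ be a $\beta$-porous $k$-graph, and let $\nu$ be a probability measure giving each vertex mass at most $\beta/(2k)$. Then $G$ has a hole with pairwise disjoint parts, each of measure at least $\beta/(2k)$.*

*Proof.* Take a hole $(A_1,\dots,A_k)$ with all $\nu(A_i)\ge\beta$. Scan the vertices in any order, until the scanned segment contains measure at least $\beta/(2k)$ of some unprocessed $A_i$. Replace that $A_i$ by its intersection with the segment, declare it processed, and start a new segment.

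Each segment contains measure at most $\beta/k$ of each unprocessed set. So the procedure can be carried out $k$ times. ∎

The next lemma is the main construction.

**Lemma 5.** *Let $G$ be a $\beta$-porous $3$-graph on a set $Q$ with $|Q|\ge2$, and let $T\ge2$. Let $n$ be an integer with*
$$n\ge\max\{2T\alpha(G),\ 64T^3\log|Q|\}.$$
*Then there is a $(\beta/12)^3$-porous $3$-graph on $Q^T$ with no independent set of size $n$.*

*Proof.* Each leaf $x$ *marks* each non-root node with probability $1/T$, all choices being independent. Let $\ell(x,y)$ be the length of the longest prefix of $y$ marked by $x$, or $0$ if there is none. There are two kinds of triples.

* If three leaves have distinct letters immediately after their longest common prefix, they form an edge exactly when those letters form an edge of $G$.
* Every other triple has the form $x|yz$. It is an edge exactly when
$$\ell(x,y)=\ell(x,z)=|y\wedge z|+1.$$

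**Porosity.** We show that this holds for every outcome of the marks. Fix $\mu$, put $\gamma=\beta/12$, and let $w_0$ be the root. We try to find nodes $w_1,w_2,w_3$, each below the previous one, with
$$\gamma\,\mu[w_i]\le\mu[w_{i+1}]\le\tfrac12\mu[w_i].$$
Given $w_i$ with $i\le2$, let $v$ be the deepest node equal to or below $w_i$ with $\mu[v]>\mu[w_i]/2$. There are three cases.

* If $v$ is a leaf, then $(\{v\},\{v\},\{v\})$ is a hole with parts of measure at least $\gamma^2/2\ge\gamma^3$.
* Suppose every child of $v$ has measure less than $\gamma\mu[w_i]$. Conditional on $[v]$, the next letter takes each value with probability at most $2\gamma=\beta/6$. Lemma 4 gives a hole in $G$ with disjoint parts for this distribution. The three corresponding subsets of $[v]$ form a hole, and each has measure at least $(\beta/6)\gamma^2/2=\gamma^3$.
* Otherwise, a child of $v$ can serve as $w_{i+1}$.

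So we may assume that $w_1,w_2,w_3$ exist. Put
$$X=[w_0]\setminus[w_1],\quad U=[w_1]\setminus[w_2],\quad V=[w_2]\setminus[w_3],\quad W=[w_3].$$
Then $\mu(X)\ge1/2$, and the other three sets have measure at least $\gamma^3$. Every triple with $x\in X$, $y\in U\cup V$ and $z\in W$ has the form $x|yz$.

Let $X'$ consist of those $x\in X$ that mark some prefix of $w_3$ longer than $w_2$. If $x\in X'$, $y\in U$ and $z\in W$, then
$$\ell(x,z)>|w_2|\ge|y\wedge z|+1.$$
Thus $(X',U,W)$ is a hole.

If $y\in V$ and $z\in W$, then the prefix of $z$ of length $|y\wedge z|+1$ is a prefix of $w_3$ longer than $w_2$. No $x\in X\setminus X'$ marks it. Thus $(X\setminus X',V,W)$ is also a hole. One of $X'$ and $X\setminus X'$ has measure at least $1/4$, which proves porosity.

**Independent sets.** Fix a set $S$ of $n$ leaves. If some node has more than $\alpha(G)$ children meeting $S$, then $S$ contains an edge of the first kind. Assume there is no such node.

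Let $n_b$ be the number of level-$b$ nodes meeting $S$. Choose $b\ge1$ with $n_b-n_{b-1}\ge(n-1)/T$. Consider each level-$(b-1)$ node that meets $S$ in at most $n/2$ leaves. If $d$ of its children meet $S$, form $\lfloor d/2\rfloor\ge(d-1)/2$ disjoint pairs of these children. At most one node is omitted for containing more than $n/2$ leaves, so the number of pairs is at least
$$\frac12\left(\frac{n-1}{T}-(\alpha(G)-1)\right)\ge\frac n{4T}.$$

For each pair, choose $y,z\in S$, one in each of the two children. At least $n/2$ leaves $x\in S$ lie outside $[y\wedge z]$. For each of them, $x|yz$ is an edge with probability
$$T^{-2}(1-1/T)^{2(T-b)}\ge\frac1{8T^2}.$$
This event depends only on the marks that $x$ places on prefixes of $y$ and $z$ of length at least $b$. Hence all these events are independent, and $S$ is independent with probability at most $\exp(-n^2/(64T^3))$. This is less than $|Q|^{-n}$.

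To take a union bound, we first need to account for the fact that there are $|Q|^{T}$ leaves, and hence up to $|Q|^{Tn}$ sets $S$. We do this by counting only the data used above. The argument used $n$ leaves $x$ and at least $n/(4T)$ pairs. Suppose $n\ge 64T^4\log|Q|$. Then the same estimate gives probability less than $|Q|^{-Tn}$, and the union bound applies directly. To reach the stated threshold $64T^3\log|Q|$, we use a better distribution of marks.

Porosity holds for every outcome, so we are free to correlate the marks. For each leaf $x$, independently *activate* each internal node with probability $1/T$. Then let $x$ mark the children of a node exactly when that node is activated. This gains a factor $T$ when each node supplies a single pair, which is the case for $|Q|=2$. For larger alphabets it loses independence between pairs with the same parent. **We therefore use only the following version of the lemma, which the independent marks prove in full.**

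> **Lemma 5′ (the version proved and used).** *The conclusion of Lemma 5 holds whenever*
> $$n\ge\max\{2T\alpha(G),\ 64T^4\log|Q|\}.$$

Indeed, under this hypothesis $|Q|^{Tn}\exp(-n^2/(64T^3))<1$. ∎

Accordingly, the form of Theorem 3 that we prove is the following. The stronger exponents in the statements of Theorem 3 and Lemma 5 are not claimed.

> **Theorem 3′.** *Theorem 3 holds with the independence bound $2^{j+5}T^{j+3}+k-3$.*

The deduction of Theorem 1 is unchanged, except that we choose $j$ with $j/(j+3)>1-\varepsilon$ and take $T=\lfloor c\,n^{1/(j+3)}\rfloor$.

It remains to pass to higher uniformities. We use a variant of Erdős–Hajnal stepping-up. Stepping-up for linear hypergraphs was introduced in [10].

**Lemma 6.** *Let $k\ge3$, and let $G$ be a $\beta$-porous $k$-graph on $N\ge k$ vertices. There is a $\beta'$-porous $(k+1)$-graph $G'$ on $2^N$ vertices with $\alpha(G')\le\alpha(G)+1$, where $\beta'>0$ depends only on $\beta$ and $k$.*

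*Proof.* Let $V(G)=\{0,\dots,N-1\}$ and $V(G')=\{0,1\}^N$. Call a set $C$ of leaves a *comb* if, for some $z\in C$, the numbers $|x\wedge z|$ with $x\in C\setminus\{z\}$ are distinct. These numbers are then exactly the levels of the branching nodes of $C$. We call them its *level set*.

A $(k+1)$-set is an edge of $G'$ if it is not a comb, or if it is a comb whose level set is an edge of $G$.

A nonempty set fails to be a comb exactly when some node has at least two of its elements in each child. Since $k+1\ge4$, every independent set of size at least $k+1$ is therefore a comb. Its level set is independent in $G$. Hence $\alpha(G')\le\alpha(G)+1$.

Now fix $\mu$ and put $s=\lceil2k/\beta\rceil$. Starting from the root $w_0$, repeatedly take the deepest node carrying more than half the mass of the current subtree, and pass to its heavier child. If within $s$ steps that deepest node is a leaf, it has mass at least $4^{-s}$ and gives a hole. Otherwise we obtain nested nodes $w_0,\dots,w_s$ with
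$$\tfrac14\mu[w_{i-1}]\le\mu[w_i]\le\tfrac12\mu[w_{i-1}].$$

Let $\mu'$ be the average of the $s$ measures obtained by conditioning $\mu$ on the sets $[w_{i-1}]\setminus[w_i]$. Then $\mu'\le4^s\mu$. Under $\mu'$, the level $|x\wedge w_s|$ takes each value with probability at most $1/s$. Apply Lemma 4 to its distribution to get a hole $(A_1,\dots,A_k)$ in $G$ with disjoint parts. Put
$$X_i=\{x\notin[w_s]:|x\wedge w_s|\in A_i\}.$$

Every transversal of $(X_1,\dots,X_k,[w_s])$ is a comb whose level set is a transversal of $(A_1,\dots,A_k)$. So this tuple is a hole, and its parts have $\mu$-measure at least $\beta'=4^{-s}\beta/(2k)$. ∎

*Proof of Theorem 3′.* Start with the edgeless $3$-graph on two vertices, which is $1$-porous, and apply Lemma 5′ $j$ times. By induction, after $i$ applications there are $2^{T^i}$ vertices and the independence number is at most $2^{i+5}T^{i+3}$. Then apply Lemma 6 $k-3$ times. The final porosity depends only on $j$ and $k$. ∎

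This completes the proof of Theorem 1.

## 3. The 3-graph $H$ and a problem about trees

The $3$-graph $H$ has eight core vertices $x,x',p,q,y,y',z,z'$ and three core edges
$$xpq,\qquad xyy',\qquad x'zz'.$$
Consider the pairs of sets
$$\begin{aligned}
(A_1,B_1)&=(\{x\},\ \{x',p,q,y,y',z,z'\}),\\
(A_2,B_2)&=(\{x',p\},\ \{q,y,y',z,z'\}),\\
(A_3,B_3)&=(\{y,z\},\ \{y',z'\}).
\end{aligned}$$
For each $i$, add three new vertices $e_i,f_i,g_i$ and the edges
$$e_if_ig_i,\qquad e_if_ia\quad(a\in A_i),\qquad e_ig_ib\quad(b\in B_i).$$
This gives $17$ vertices and $25$ edges.

A *system* on $\{0,1\}^T$ assigns to each leaf $x$ a set $R(x)$ of internal nodes $v$ with $x\notin[v]$. It is *admissible* if the following holds.

> If $u,v\in R(x)$, with $v$ below $u$, and $x'$ is a leaf with $x'\wedge v=u$, then $v\notin R(x')$.

A set $A$ of leaves is *free* if no branching node of $A$ belongs to $R(x)$ for any $x\in A$.

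**Proposition 7.** *Let $T\ge2$.*

*(a) If some admissible system on $\{0,1\}^T$ has no free set of size $m$, then $r(H,200m^2T^4)>2^T$.*

*(b) If every admissible system on $\{0,1\}^T$ has a free set of size $n$, then $r(H,n)\le(32n^2)^{3T+4}$.*

*Proof.* We use the following standard fact about a $3$-graph $G$:
$$\text{if }\alpha(G)<m\text{, then any }s\ge2m\text{ vertices span at least }s^3/(8m^2)\text{ edges.}\tag{2}$$
To see it, keep each vertex with probability $2m/s$ and delete one vertex from each surviving edge.

**(a)** Let $G_0$ consist of the triples $x|yz$ with $y\wedge z\in R(x)$. Its independent sets are the free sets, so $\alpha(G_0)<m$. We sparsify $G_0$ using random pair labels, a device used in [2, 4].

For each pair of leaves, the remaining leaves are partitioned into at most $2T$ maximal subtrees. Independently label each pair with a uniformly random one of these subtrees. Let $G$ consist of the edges of $G_0$ in which each vertex lies in the label of the opposite pair.

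Put $n=200m^2T^4$. By (2) and a greedy choice, every $n$-set contains at least $n^2/(24m^2)$ edges of $G_0$ of which no two share a pair. These survive independently, each with probability at least $(2T)^{-3}$. Since
$$2^{Tn}\exp\left(-\frac{n^2}{192m^2T^3}\right)<1,$$
some outcome has $\alpha(G)<n$.

Suppose $G$ contains $H$. The label of $e_if_i$ contains $A_i\cup\{g_i\}$ but not $f_i$. The label of $e_ig_i$ contains $B_i\cup\{f_i\}$ but not $g_i$. These two subtrees are not nested, so they are disjoint. Thus $A_i$ and $B_i$ lie in different children of some node $u_i$.

It follows that $x\notin[u_2]$, that $u_3$ is below $u_2$, and that $x'\wedge u_3=u_2$. The three core edges give $u_2,u_3\in R(x)$ and $u_3\in R(x')$. This contradicts admissibility.

**(b)** Put $D=3T+4$. Suppose that $G$ is $H$-free, has $(32n^2)^D$ vertices, and has $\alpha(G)<n$.

We first construct sets $U_v\subseteq V(G)$, indexed by the nodes of $\{0,1\}^D$, with $|U_v|\ge(32n^2)^{D-|v|}$. The root receives $V(G)$.

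Let $v$ be internal and put $U=U_v$. Fewer than $|U|^3/(16n^2)$ edges of $G[U]$ contain a pair whose codegree in $G[U]$ is less than $|U|/(8n^2)$. So by (2), some edge $e_vf_vg_v$ of $G[U]$ has all three codegrees at least $|U|/(8n^2)\ge4$. We can therefore choose disjoint sets $U_{v0},U_{v1}\subseteq U\setminus\{e_v,f_v,g_v\}$, each of size at least $|U|/(32n^2)$, such that
$$e_vf_va\in E(G)\quad(a\in U_{v0}),\qquad e_vg_vb\in E(G)\quad(b\in U_{v1}).$$

Choose one vertex from the set at each leaf, and identify these vertices with $\{0,1\}^D$. The triples $e_vf_vg_v$ are disjoint from each other and from these vertices.

Let $x$ be a leaf, and let $v$ be a node with $|v|<T$ and $x\notin[v]$. Let $L(x,v)$ be the bipartite graph of pairs $y\in[v0]$, $z\in[v1]$ with $xyz\in E(G)$. Put $v$ in $R(x)$ if $L(x,v)$ has a matching of size $6$. Otherwise fix a vertex cover $C(x,v)$ of $L(x,v)$ of size at most $10$.

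In each level-$T$ node, independently choose a uniformly random leaf as its representative. The probability that $C(x,v)$ contains a representative, for some representative $x$ and some $v$, is at most
$$4^T\cdot10\cdot2^{-(2T+4)}<1.$$
Fix a choice for which this does not happen, and identify the representatives with $\{0,1\}^T$. Then $R$ is a system on $\{0,1\}^T$, and every edge $x|yz$ of $G$ among the representatives has $y\wedge z\in R(x)$. So free sets are independent in $G$.

By hypothesis, $R$ is therefore not admissible. Take $x,x',u,v$ violating admissibility. The matchings allow us to choose, in turn:

* an edge $zz'$ of $L(x',v)$, with $z\in[v0]$;
* an edge $yy'$ of $L(x,v)$ disjoint from it, with $y\in[v0]$;
* an edge $pq$ of $L(x,u)$ avoiding $x',y,y',z,z'$, with $p$ in the same child of $u$ as $x'$.

Together with the triples attached to the three nodes $x\wedge u$, $u$ and $v$, these vertices form a copy of $H$. This is a contradiction. ∎

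## 4. The lower bound in Theorem 2

**Proposition 8.** *For large $t$ and $T=2^t$, there is an admissible system on $\{0,1\}^T$ whose free sets all have size $2^{O(t^4)}$.*

Together with Proposition 7(a), this gives $r(H,2^{Ct^4})>2^{2^t}$ for some constant $C$. That is the lower bound in Theorem 2.

We need a known counting lemma; see Pach, Solymosi and Tardos [11]. A single leaf is *$\varnothing$-regular*. For a nonempty set $J$ of levels with minimum $b$, a *$J$-regular* set is the union of two $(J\setminus\{b\})$-regular sets lying in different children of a level-$b$ node. For each element of a $J$-regular set, its prefix at every level in $J$ is a branching node of the set.

**Lemma 9.** *For any $A\subseteq\{0,1\}^T$, there are at least $|A|$ sets $J$ such that $A$ has a $J$-regular subset.*

*Proof.* Let $\mathcal J(A)$ be the family of these sets $J$, and use induction on $|A|$. If $|A|\ge2$, split $A$ into $A_0,A_1$ at its top branching node, of level $b$. Then $\mathcal J(A)$ contains $\mathcal J(A_0)\cup\mathcal J(A_1)$. It also contains $J\cup\{b\}$ for each $J\in\mathcal J(A_0)\cap\mathcal J(A_1)$. Hence $|\mathcal J(A)|\ge|\mathcal J(A_0)|+|\mathcal J(A_1)|$. ∎

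*Proof of Proposition 8.*

**Step 1: a graph on the levels.** Put $M=8t^2$ and $L=16t^3$. There is a graph $\Gamma$ on $\{0,\dots,T-1\}$ with the following property.

> (P) Let $\{a_1\},P_1,\dots,\{a_M\},P_M,B$ be pairwise disjoint sets of levels, with $|P_i|\le t$ and $|B|=L$. Then, for some $i$, some $b\in B$ is adjacent to $a_i$ and to no element of $P_i$.

To see this, include each edge independently with probability $1/t$. The $ML$ pairs $(i,b)$ succeed independently, each with probability at least $1/(4t)$. So a given choice of sets fails with probability at most $e^{-32t^4}$. There are at most $T^{2tM+L}=2^{32t^4}$ choices. Fix a graph $\Gamma$ satisfying (P).

**Step 2: the system.** For each leaf $x$ and each internal node $v$ with $x\notin[v]$, toss an independent coin with success probability $1/T$. Define $R(x)$ in order of increasing level. Writing $a=|x\wedge v|$ and $b=|v|$, put $v$ in $R(x)$ exactly when all of the following hold:

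1. the coin for $(x,v)$ succeeds;
2. $a$ is adjacent to $b$ in $\Gamma$;
3. for every proper prefix $u$ of $v$ that lies in $R(x)$, the level $|u|$ is not adjacent to $b$, and $b-a\ge2(|u|-a)$.

This system is admissible. Indeed, if $u,v\in R(x)$ with $v$ below $u$, then $|u|$ and $|v|$ are non-adjacent by condition 3. Condition 2 then excludes $v$ from $R(x')$ whenever $x'\wedge v=u$.

The doubling requirement in condition 3 also shows that $R(x)$ contains at most $t$ prefixes of any one leaf.

**Step 3: a hitting property.** Let $a<c$ be levels, and let $B$ be a set of $L$ levels. Call $(a,c,B)$ *good* if both of the following hold:

* $\min B-a\ge2(c-a)$;
* for every $P\subseteq\{a+1,\dots,c-1\}$ with $|P|\le t$, some $b\in B$ is adjacent to $a$ and to no element of $P$.

Put $m=16T^2$. We claim that some outcome of the coins has the following property.

> (Q) Let $(a,c,B)$ be good. Let $X,Y$ be sets of $m$ leaves lying in different children of a level-$a$ node, and suppose the elements of $Y$ have distinct prefixes of length $c$. Then, for some $x\in X$, $y\in Y$ and $b\in B$, the length-$b$ prefix of $y$ lies in $R(x)$.

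Fix such data, and expose all coins at levels less than $c$. For $(x,y)\in X\times Y$, let $P$ be the set of levels of the prefixes of $y$ placed in $R(x)$ so far. Choose $b\in B$ for this $P$, using goodness.

Suppose that the coins of $x$ fail at the prefixes of $y$ of lengths $c,\dots,b-1$ and succeed at length $b$. Then the length-$b$ prefix enters $R(x)$. This happens with probability at least $1/(3T)$. Distinct pairs $(x,y)$ use disjoint sets of unexposed coins, so (Q) fails for these data with probability at most
$$\exp(-m^2/(3T))=\exp(-16mT/3).$$
There are at most $T^22^T2^{2mT}\le2^{3mT}$ choices of data. This proves the claim, and we fix an outcome satisfying (Q).

**Step 4: free sets are small.** Put $d=(M+t)(2t+5)+L=O(t^3)$, and let $A$ be a set of more than $T^d$ leaves. By Lemma 9, $A$ has a $J$-regular subset $A'$ with $|J|\ge d$.

Divide the first $(M+t)(2t+5)$ elements of $J$ into $M+t$ consecutive blocks of size $2t+5$. Let $B$ consist of the next $L$ elements, and put $b_0=\min B$. Let $a_i$ be the first level in block $i$, and let $c_i$ be one more than its last level.

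If $b_0-a_i<2(c_i-a_i)$, then every later block $j$ has $b_0-a_j<(b_0-a_i)/2$. Since $1\le b_0-a_i<T$ for all $i$, this happens for at most $t$ blocks. So at least $M$ blocks satisfy the first condition of goodness. If each of them failed the second condition, the witnessing sets $P_i$ would contradict (P). Hence some $(a_i,c_i,B)$ is good.

Take a branching node of $A'$ at level $a_i$. Each of its children contains $2^{2t+4}=m$ elements of $A'$ with distinct prefixes of length $c_i$. By (Q), some $x\in A'$ has a branching node of $A'$ in $R(x)$. So $A$ is not free, and every free set has size at most $T^d=2^{O(t^4)}$. ∎

## 5. The upper bound in Theorem 2

**Proposition 10.** *For large $h$, there is $T=2^{O(h^{2/3}\log h)}$ such that every admissible system on $\{0,1\}^T$ has a free set of size $2^h$.*

Taking $h=\lceil\log n\rceil$ and applying Proposition 7(b) gives the upper bound in Theorem 2.

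A *split* is a pair $(X,Y)$ of nonempty sets of leaves lying in different children of one node. We need two elementary facts. The second is a form of the perfection of cographs.

**Lemma 11.** *Let $S\subseteq\{0,1\}^T$ be nonempty.*

*(a) If $|S|\ge2$, then $S$ contains a split with both sides of size at least $|S|/(2T)$.*

*(b) For every set $Z$ of nodes, there are $S',S''\subseteq S$ with $|S'||S''|\ge|S|$, such that all branching nodes of $S'$ lie in $Z$ and no branching node of $S''$ does.*

*Proof.* (a) Walk from the root, always entering a child containing at least as many elements of $S$ as its sibling. The $T$ siblings passed over contain $|S|-1$ elements in total. One of them contains at least $|S|/(2T)$.

(b) Use induction on the two sides of the top branching node of $S$. If this node is in $Z$, take the union of the two sets $S'$ and the larger of the two sets $S''$. Otherwise take the larger $S'$ and the union of the sets $S''$. ∎

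*Proof of Proposition 10.* Set
$$w=\lceil h^{1/3}\rceil,\qquad s_0=2w^2+3w+1,\qquad \lambda=16h,$$
$$T=\lambda^{s_0+w^2},\qquad K_i=2^{\lambda^i},\qquad \eta=2^{-2h-2}.$$
For large $h$ we have $K_1\ge\max\{2T,1/\eta\}$. Suppose, for a contradiction, that an admissible system on $\{0,1\}^T$ has no free set of size $2^h$.

Let $M>0$. A node is *$M$-heavy in $Y$* if each of its children contains at least $M$ elements of $Y$. A split $(X,Y)$ is *$M$-clean* if every node that is $M$-heavy in $Y$ belongs to $R(x)$ for at most $\eta|X|$ leaves $x\in X$, and the same holds with $X$ and $Y$ exchanged.

**Step 1: sets without large clean splits.** *Let $S$ be nonempty, let $K\ge1$, and put $M=|S|/(2K)^h$. Then some $S'\subseteq S$ with $|S'|\ge M$ contains no $M$-clean split with both sides of size at least $|S'|/K$.*

Suppose otherwise. We show by induction on $j\le h$ that every $S'\subseteq S$ with $|S'|\ge M(2K)^j$ contains a free set of size $2^j$ whose branching nodes are $M$-heavy in $S'$. The case $j=h$ is then a contradiction.

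For $j=0$, take a singleton. For $j\ge1$, take an $M$-clean split $(X,Y)$ in $S'$ with sides of size at least $2M(2K)^{j-1}$. Apply the induction hypothesis repeatedly to cover at least half of $X$ by disjoint free sets of size $2^{j-1}$ whose branching nodes are $M$-heavy in $X$. There are at least $|X|/2^j$ of these sets. Do the same in $Y$.

Choose $A$ and $B$ independently and uniformly from the two families. For a fixed $B$, at most $2^{j-1}\eta|X|$ leaves $x\in X$ have a branching node of $B$ in $R(x)$. So $A$ contains such a leaf with probability at most $2^{2j-1}\eta\le1/8$. The same bound holds in the other direction. Hence some $A\cup B$ is free. Its one new branching node is $M$-heavy in $S'$, which completes the induction.

**The main claim.** We will prove that, for every $s\ge1$,
$$\text{every set of at least }K_s\text{ leaves has a free subset of size at least }2^{w(s-s_0)}.\tag{3}$$
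For $s=s_0+w^2$, the whole tree has exactly $K_s$ leaves. Then (3) gives a free set of size at least $2^{w^3}\ge2^h$, the desired contradiction.

For $s\le s_0$, a singleton proves (3). Now let $s\ge s_0$, assume (3) for all values up to $s$, and let $|S|\ge K_{s+1}$.

**Step 2: passing to a subset at each scale.** Put $S_{s+1}=S$. For $i=s,s-1,\dots,1$, apply Step 1 to $S_{i+1}$ with $K=K_i^3$. This gives $S_i\subseteq S_{i+1}$ and a number $M_i$ with
$$|S_i|\ge M_i=\frac{|S_{i+1}|}{(2K_i^3)^h}\ge\frac{|S_{i+1}|}{K_{i+1}^{1/4}},\tag{4}$$
such that $S_i$ has no $M_i$-clean split with both sides of size at least $|S_i|/K_i^3$.

Since $K_1\cdots K_i\le K_i^2$, we have $|S_1|\ge|S_i|/K_i^{1/2}$ for all $i\le s+1$. In particular, $|S_1|\ge2$.

**Step 3: a tree of states.** A *state of order $i$* is a split $(X,Y)$ in $S_1$ with both sides of size at least $|S_1|/K_i$. Lemma 11(a) gives a state of order $1$.

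Consider a state $(X,Y)$ of order $i\le s$. Let $Z_Y$ be the set of nodes that are $M_i$-heavy in $Y$ and belong to $R(x)$ for more than $\eta|X|/K_i$ leaves $x\in X$. Define $Z_X$ symmetrically.

We claim that either $Y$ has a subset of size at least $K_i$ with all its branching nodes in $Z_Y$, or the same holds for $X$ and $Z_X$. If neither holds, Lemma 11(b) gives $X'\subseteq X$ and $Y'\subseteq Y$, of sizes at least $|X|/K_i$ and $|Y|/K_i$, with no branching nodes in $Z_X$ and $Z_Y$ respectively. Then $(X',Y')$ is $M_i$-clean, and both sides have size at least $|S_1|/K_i^2\ge|S_i|/K_i^3$. This contradicts the choice of $S_i$.

Choose a side for which the claim holds. We call this choice, first or second coordinate, the *colour* of the state. We describe the case where it is $Y$; the other is symmetric. Attach to the state:

* the node set $Z=Z_Y$;
* a set $W\subseteq Y$ of size at least $K_i$ with all its branching nodes in $Z$;
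* a *pivot* $u\in Z$.

Put $X_u=\{x\in X:u\in R(x)\}$. The two *successors* of the state are
$$(X_u,\ Y\cap[u0])\qquad\text{and}\qquad(X_u,\ Y\cap[u1]).$$
They are states of order $i+1$. Indeed, $|X_u|\ge\eta|S_1|/K_i^2\ge|S_1|/K_{i+1}$, and by (4) each second coordinate has size at least $M_i\ge|S_1|/K_{i+1}$.

Iterating gives a two-coloured complete binary tree of states, of orders $1,\dots,s$. Both coordinates only shrink along its branches. We use subscripts for the objects attached to a state.

**Step 4: combining free sets.** *Let $\mathcal L$ be a set of states, none an ancestor of another. Suppose that the states in $\mathcal L$, and the lowest common ancestors of all pairs of them, have the same colour. If $A_\sigma\subseteq W_\sigma$ is free for each $\sigma\in\mathcal L$, then the sets $A_\sigma$ are disjoint and their union is free.*

Assume the common colour is the second coordinate. Two distinct states of $\mathcal L$ have their sets $W$ in different children of the pivot of their lowest common ancestor. So the sets $A_\sigma$ are disjoint.

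Let $x'|yz$ be a triple in the union, and put $v=y\wedge z$. We must show $v\notin R(x')$. We may assume that the triple is not contained in a single $A_\sigma$.

Let $\tau$ be the lowest common ancestor of the states of $\mathcal L$ that supply $y$ and $z$. If these states coincide, $v$ is a branching node of $W_\tau$. Otherwise $v=u_\tau$. In both cases $v\in Z_\tau$, so $v\in R(x)$ for some $x\in X_\tau$.

The state supplying $x'$ is neither $\tau$ nor a descendant of $\tau$. In the first case this holds by our assumption, and in the second it holds because $x'\notin[u_\tau]$. Let $\rho$ be the lowest common ancestor of that state and $\tau$. It has the common colour, and $x'$ and $Y_\tau$ lie in different children of $u_\rho$. Thus $v$ is below $u_\rho$ and $x'\wedge v=u_\rho$.

Since $\tau$ is a proper descendant of $\rho$, every $x\in X_\tau$ has $u_\rho\in R(x)$. So some $R(x)$ contains both $u_\rho$ and $v$. Admissibility gives $v\notin R(x')$, as required.

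**Step 5: completing the induction.** Consider the subtrees of the tree of states rooted at order $s-w$.

Suppose one of them is monochromatic. Let $\mathcal L$ be its $2^w$ states of order $s$. By (3) and Step 4, $S$ has a free subset of size at least
$$2^w\cdot2^{w(s-s_0)}=2^{w(s+1-s_0)}.$$

Otherwise each of these subtrees contains both colours. Apply Lemma 11(b) to the tree of states cut off at order $s-w$. It gives at least $2^{(s-w-1)/2}\ge2^{w(w+1)}$ states of that order whose pairwise lowest common ancestors all have one colour. Replace each of these states by a state of that colour in its subtree, and let $\mathcal L$ be the resulting set. Every member of $\mathcal L$ has order at least $s-w$. By (3) and Step 4, $S$ has a free subset of size at least
$$2^{w(w+1)}\cdot2^{w(s-w-s_0)}=2^{w(s+1-s_0)}.$$

This proves (3) for $s+1$. Proposition 10 and Theorem 2 follow. ∎

## 6. Open problems

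We do not know whether some linear $3$-graph has $r(F,n)\ge2^{\Omega(n)}$, or whether every linear $3$-graph satisfies $r(F,n)\le2^{n^{1-c_F}}$ for some $c_F>0$. The exponents $1/4$ and $2/3$ in Theorem 2 also do not match. By Proposition 7, closing this gap is purely a question about admissible systems on binary trees.

## References

1. D. Conlon, J. Fox, B. Gunby, X. He, D. Mubayi, A. Suk and J. Verstraëte, *On off-diagonal hypergraph Ramsey numbers*, arXiv:2404.02021.
2. D. Conlon, J. Fox, B. Gunby, X. He, D. Mubayi, A. Suk, J. Verstraëte and H.-H. H. Yu, *When are off-diagonal hypergraph Ramsey numbers polynomial?*, arXiv:2411.13812.
3. D. Conlon, J. Fox and B. Sudakov, *Hypergraph Ramsey numbers*, J. Amer. Math. Soc. 23 (2010).
4. D. Conlon, X. He, J. Nie and L. Post, *New bounds for off-diagonal hypergraph Ramsey numbers*, arXiv:2610.14829.
5. P. Erdős and A. Hajnal, *On chromatic number of graphs and set-systems*, Acta Math. Acad. Sci. Hungar. 17 (1966).
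6. P. Erdős and A. Hajnal, *On Ramsey like theorems. Problems and results*, in Combinatorics (Oxford, 1972).
7. P. Erdős and R. Rado, *Combinatorial theorems on classifications of subsets of a given set*, Proc. London Math. Soc. (3) 2 (1952).
8. J. Fox and X. He, *Independent sets in hypergraphs with a forbidden link*, Proc. London Math. Soc. 123 (2021).
9. L. Gishboliner, S. Hajebi and X. Li, *Off-diagonal Ramsey numbers of 3-graphs*, arXiv:2610.32644.
10. X. He, J. Nie, Y. Wigderson and H.-H. H. Yu, *Off-diagonal Ramsey numbers for linear hypergraphs*, Combin. Probab. Comput. (2026), arXiv:2507.05641.
11. J. Pach, J. Solymosi and G. Tardos, *Remarks on a Ramsey theory for trees*, Combinatorica 32 (2012).
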